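\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Euclidean minima in higher unit rank]{The failure of Davenport's theorem on Euclidean minima in higher unit rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davenport proved that the Euclidean minimum of a number field of unit rank one is at least a constant times the square root of the absolute discriminant. We show that this inequality is false in every signature of unit rank at least two, and that it fails for almost all totally real cubic fields. On the Extended Riemann Hypothesis, we also prove that it survives in every rank after division by the regulator and an arbitrarily small power of the discriminant.
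\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be a number field with ring of integers $\cO_K$, discriminant $D_K$ and signature $(r,s)$, so that its unit rank is $r+s-1$. The Euclidean minimum of $K$ is
\[
M(K)=\sup_{\xi\in K}\ \inf_{\gamma\in\cO_K}|N_{K/\Q}(\xi-\gamma)|.
\]
The field is norm-Euclidean if $M(K)<1$, and it is not norm-Euclidean if $M(K)>1$.

Around 1950, Davenport \cite{Dav1,Dav2,Dav3} proved that there is an absolute constant $c>0$ such that
\begin{equation}\label{eq:dav}
M(K)\ge c\sqrt{|D_K|}
\end{equation}
for all real quadratic, complex cubic and totally complex quartic fields; see also Cassels \cite{Cas}. These are the fields of unit rank one, and in rank zero the inequality is elementary. It follows that only finitely many such fields are norm-Euclidean. Explicit forms of \eqref{eq:dav} underlie the attempts to list them, including the recent determination in the complex cubic case by Bagger, Booker and Trudgian \cite{BBT}.

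The next case is that of totally real cubic fields. Here $M(K)\le\frac18\sqrt{D_K}$ by a theorem of Remak (see \cite{Lem1}), so \eqref{eq:dav} would give the exact order of $M(K)$. Heilbronn \cite{Hei1} proved by an arithmetical argument that only finitely many cyclic cubic fields are norm-Euclidean, but he suspected that infinitely many non-cyclic ones are; see \cite[\S9]{Lem2}. If he was right, then \eqref{eq:dav} must break down.

For general lattices it does break down. Shapira \cite{Sha} showed that, for $n\ge3$, the product of the coordinates takes arbitrarily small values on every translate of almost every lattice in $\R^n$. However, rings of integers form a countable and very special family of lattices. We know of no earlier example of a sequence of fields of fixed degree with $M(K)=o(\sqrt{|D_K|})$. We determine all signatures in which such a sequence exists.

\begin{theorem}\label{T:main}
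The infimum of $M(K)/\sqrt{|D_K|}$ over all number fields of signature $(r,s)$ is positive if and only if $r+s\le2$.
\end{theorem}

The failure of \eqref{eq:dav} is in fact typical. Theorem~\ref{T:poly} below makes this precise in each of these signatures with a real place. For cubic fields we can order by discriminant; recall that there are $\asymp X$ totally real cubic fields with $D_K\le X$ \cite{DH}.

\begin{theorem}\label{T:cubic}
Let $\delta>0$, and consider the totally real cubic fields with $M(K)\ge\delta\sqrt{D_K}$.
\begin{enumerate}
\item[(i)] The number of them with $D_K\le X$ is $o(X)$ as $X\to\infty$.
\item[(ii)] Only finitely many of them have any given class number.
\end{enumerate}
\end{theorem}

Part (ii) is a direct combination of Shapira's theorem with a theorem of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}. That combination concerns most ideal classes of a field, and says nothing about the principal class when the class number is large. Part (i) and Theorem~\ref{T:main} therefore need another argument. Our upper bounds come with no rate of decay, and they do not answer Heilbronn's question.

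We also give two lower bounds which remain valid in higher rank. Write $R_K$ and $h_K$ for the regulator and the class number, and ERH for the Riemann Hypothesis for Dedekind zeta functions.

\begin{theorem}\label{T:lower}
Assume ERH.
\begin{enumerate}
\item[(i)] For every $\eps>0$ and every field $K$ of degree $n\ge2$,
\[
M(K)\gg_{n,\eps}\frac{|D_K|^{1/2-\eps}}{R_K}\gg_{n,\eps}h_K|D_K|^{-2\eps}.
\]
\item[(ii)] If $K$ is cyclic of odd prime degree $\ell$ and prime conductor $p$, with $p$ sufficiently large in terms of $\ell$, then
\[
M(K)\ge\frac{\log p}{61\log\log p}.
\]
\end{enumerate}
\end{theorem}

By (i), a power saving in Theorem~\ref{T:main} would require regulators as large as a power of the discriminant. Part (ii) uses only the Riemann Hypothesis for Dirichlet $L$-functions, recently proved by Alp\"oge and Claude (see \cite{Ban}). Proofs of ERH have also been announced, but we keep it as a hypothesis. Theorems~\ref{T:main} and~\ref{T:cubic} use neither statement.

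\section{Overview}\label{sec:overview}

We first restate the problem in terms of lattices. Put $d=r+s$, $n=r+2s$ and
\[
V=V_1\times\dots\times V_d=\R^r\times\C^s,
\]
with the real factors first. For $x\in V$ let $|x|=\max_i|x_i|$ and $N(x)=\prod_i|x_i|^{[V_i:\R]}$. We use twice Lebesgue measure on each complex factor, so that $\cO_K\subset V$ has covolume $\sqrt{|D_K|}$. For a set $Y\subset V$ and a lattice $\Lambda\subset V$, define
\[
m(Y)=\inf_{y\in Y}N(y),\qquad
\mu(\Lambda)=\frac{\sup_{x\in V}m(x+\Lambda)}{\covol(\Lambda)}.
\]
Then $\mu(a\Lambda)=\mu(\Lambda)$ for every invertible element $a$ of the ring $V$. For every lattice $\Lambda\subseteq\cO_K$ we have
\begin{equation}\label{eq:transfer}
M(K)\le[\cO_K:\Lambda]\,\mu(\Lambda)\sqrt{|D_K|}.
\end{equation}

In order to treat all signatures together, we set
\[
(F,\fo)=\begin{cases}(\R,\Z)&\text{if }r\ge1,\\ (\C,\Z[i])&\text{if }r=0,\end{cases}
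\qquad \nu=\dim_FV.
\]
Thus $V_1=F$. An \emph{$\fo$-lattice} is the $\fo$-span of an $F$-basis of $V$. In Sections~\ref{sec:I}--\ref{sec:poly} we assume that $d\ge3$.

In Section~\ref{sec:I} we find $\fo$-lattices on which $\mu$ is arbitrarily small. We start with the ring of integers of one fixed field. Only finitely many of its translates are bad, in the sense that $m$ is large on them. A small shear creates no new bad translates, and a suitable one removes all the old ones. This is the step that needs unit rank at least two. In Section~\ref{sec:II} we deduce that $\mu$ vanishes almost everywhere on certain tori in the space of lattices.

Section~\ref{sec:poly} brings in number fields. The ring attached to a polynomial with large coefficients can be rescaled to lie very close to one of these tori. Its position is given by the fractional parts of certain algebraic integers, and we show that these are equidistributed. In Section~\ref{sec:proofs} we combine this with known counts of maximal orders to prove Theorems~\ref{T:main} and~\ref{T:cubic}. Section~\ref{sec:lower}, which is independent of Sections~\ref{sec:I}--\ref{sec:proofs}, contains the proof of Theorem~\ref{T:lower}.

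\section{Lattices with small minima I}\label{sec:I}

The goal of this section is the following result.

\begin{prop}\label{P:small}
For every $\delta>0$ there is an $\fo$-lattice $\Lambda\subset V$ with $\mu(\Lambda)\le\delta$.
\end{prop}

For $V=\R^n$ this is due to Shapira \cite{Sha}. Like his proof, ours rests on a theorem of Berend and is in the spirit of the isolation theorem of Cassels and Swinnerton-Dyer \cite{CSD}. We need three lemmas.

\begin{lemma}\label{L:usc}
Let $\Lambda\subset V$ be a lattice. The functions $(g,x)\mapsto m(g(x+\Lambda))$ on $\mathrm{GL}_\R(V)\times V/\Lambda$, and $g\mapsto\mu(g\Lambda)$ on $\mathrm{GL}_\R(V)$, are upper semicontinuous.
\end{lemma}

\begin{proof}
The first function is an infimum of continuous functions. Taking the supremum over the compact space $V/\Lambda$ preserves upper semicontinuity, and the covolume is continuous.
\end{proof}

Fix a field $K_0$ of signature $(r,s)$ which contains $\fo$ and is not a CM field. If $r\ge1$, any field of this signature will do. If $r=0$, take $K_0=\Q(i,2^{1/s})$ and embed it in $V$ by the $s$ embeddings which fix $i$. It is not a CM field, since for $s\ge3$ its subfield $\Q(2^{1/s})$ has both real and non-real embeddings. Let $\Lambda_0=\cO_{K_0}\subset V$, which is an $\fo$-lattice.

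\begin{lemma}[Cerri \cite{Cer}]\label{L:finite}
For every $\delta>0$, the set
\[
E=\{x\in V:\ m(x+\Lambda_0)\ge\delta\}
\]
is a finite union of cosets of $\Lambda_0$, and is stable under the units of $K_0$.
\end{lemma}

\begin{proof}
Berend \cite{Ber} proved that a commutative semigroup of endomorphisms of a torus has no infinite proper closed invariant subset, provided that:
\begin{enumerate}
\item[(a)] some element has the property that all its powers have irreducible characteristic polynomial;
\item[(b)] each common eigenvector has an eigenvalue of modulus greater than $1$ for some element;
\item[(c)] there are two multiplicatively independent elements.
\end{enumerate}
Consider the units acting on $V/\Lambda_0$. Conditions (b) and (c) follow from Dirichlet's unit theorem, as $d\ge3$. Since $K_0$ is not a CM field, each of its proper subfields has smaller unit rank. Hence some unit has no positive power in a proper subfield, which gives (a). The set $E/\Lambda_0$ is closed by Lemma~\ref{L:usc}, is invariant because units preserve $N$, and does not contain $0$.
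\end{proof}

\begin{lemma}\label{L:units}
Suppose that $E$ is non-empty. There are units $\alpha,\beta$ of $K_0$ with $|\alpha_1|\le|\alpha_2|$ and $|\beta_1|\le|\beta_2|$, and a number $\eta>0$, with the following property. If $x\in V$ and
\[
\dist(\alpha^jx,E)\le\eta,\qquad\dist(\beta^jx,E)\le\eta\qquad\text{for all }j\ge0,
\]
then $x\in E$.
\end{lemma}

\begin{proof}
The vectors $(\log|u_i|)_i$, where $u$ is a unit, form a lattice in the hyperplane $\sum_i[V_i:\R]\lambda_i=0$. This lattice meets every non-empty open cone in the hyperplane. As $d\ge3$, we may therefore choose $\alpha$ and $\beta$ with
\[
|\alpha_1|<|\alpha_2|,\quad|\alpha_i|>1\ \ (i\ne3),\qquad
|\beta_1|<|\beta_2|,\quad|\beta_3|>1.
\]
Let $\rho$ be the least distance between distinct points of $E$, let $C=\max(|\alpha|,|\beta|)$, and put $\eta=\rho/(2C+2)$.

Write $x=y+w$ with $y\in E$ and $|w|\le\eta$. Suppose that $|\alpha^jw|\le\eta$ for some $j\ge0$. Then $\alpha^{j+1}x$ is within $C\eta$ of $\alpha^{j+1}y\in E$. It is also within $\eta$ of some point of $E$, and the two points coincide because $(C+1)\eta<\rho$. Hence $|\alpha^{j+1}w|\le\eta$. By induction $\alpha^jw$ is bounded, so $w_i=0$ for $i\ne3$. The same argument with $\beta$ gives $w_3=0$.
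\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:small}]
Since $\covol(\Lambda_0)\ge1$, we may assume that $E$ is non-empty. For $T\in\Hom_F(V_2,V_1)$ define the shear
\[
u_T(x)=(x_1+Tx_2,x_2,\dots,x_d),
\]
and let
\[
E_T=\{x\in V:\ m(u_T(x+\Lambda_0))\ge\delta\}.
\]
The $\fo$-lattice $u_T\Lambda_0$ has the same covolume as $\Lambda_0$, so it suffices to find $T$ for which $E_T$ is empty.

We first show that $E_T\subseteq E$ when $T$ is small. By Lemma~\ref{L:usc} and the compactness of $V/\Lambda_0$, there is $\tau>0$ such that every point of $E_T$ is within $\eta$ of $E$ whenever $\|T\|\le\tau$. For any unit $a$ we have $au_T=u_{T'}a$, where
\[
T'(y)=a_1T(a_2^{-1}y),\qquad\|T'\|=|a_1/a_2|\,\|T\|.
\]
Hence $aE_T=E_{T'}$. If $\|T\|\le\tau$ and $a$ is $\alpha^j$ or $\beta^j$ with $j\ge0$, then $\|T'\|\le\tau$, and so every point of $aE_T$ is within $\eta$ of $E$. Lemma~\ref{L:units} now gives $E_T\subseteq E$.

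Next fix $x\in E$. The set of $T$ with $x\notin E_T$ is open by Lemma~\ref{L:usc}, and we claim that it is dense. Given $T_0$, take $y_2\in V_2$ large, and choose $v\in x+\Lambda_0$ at a bounded distance from $(-T_0y_2,y_2,0,\dots,0)$. Then $v_1+T_0v_2$ is bounded, while $|v_2|$ is as large as we please. There is $S\in\Hom_F(V_2,V_1)$ with
\[
Sv_2=-(v_1+T_0v_2),\qquad\|S\|=|v_1+T_0v_2|/|v_2|.
\]
The first coordinate of $u_{T_0+S}(v)$ vanishes, so $x\notin E_{T_0+S}$. This proves the claim.

As $E/\Lambda_0$ is finite, some $T$ with $\|T\|\le\tau$ lies in all of these dense open sets. For this $T$, the set $E_T$ is contained in $E$ and disjoint from it, and so is empty.
\end{proof}

\section{Lattices with small minima II}\label{sec:II}

Write $V=F\times V'$, where $V'=V_2\times\dots\times V_d$. For an $F$-basis $\omega=(\omega_1,\dots,\omega_{\nu-1})$ of $V'$ and $\bz\in F^{\nu-1}$, let $\Lambda(\bz,\omega)$ be the $\fo$-lattice with basis
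\[
(1,0),\quad(z_1,\omega_1),\quad\dots,\quad(z_{\nu-1},\omega_{\nu-1}).
\]
It depends only on the class of $\bz$ in the torus $\mathbb T=(F/\fo)^{\nu-1}$. Let $G=\mathrm{SL}_F(V)$. The orbit $\cX=G\Lambda(0,\omega)$ is isomorphic to $\mathrm{SL}_\nu(F)/\mathrm{SL}_\nu(\fo)$, and so carries a $G$-invariant probability measure.

\begin{prop}\label{P:torus}
For every basis $\omega$, we have $\mu=0$ almost everywhere on $\cX$, and $\mu(\Lambda(\bz,\omega))=0$ for almost all $\bz\in\mathbb T$.
\end{prop}

\begin{proof}
Every $\fo$-lattice is a scalar multiple of a member of $\cX$. By Proposition~\ref{P:small} and Lemma~\ref{L:usc}, the set $\{\mu<\delta\}\subset\cX$ is therefore non-empty and open for each $\delta>0$.

For $t>0$ let $a_t\in G$ be multiplication by $(t^{\nu-1},t^{-1},\dots,t^{-1})\in V$. These maps preserve $\mu$. Call $\Lambda\in\cX$ \emph{generic} if $a_t\Lambda$ visits every non-empty open set for arbitrarily large $t$. Then $\mu(\Lambda)=0$ for generic $\Lambda$. By Moore's theorem \cite{Moo} the group $\{a_t\}$ acts ergodically on $\cX$, so almost every lattice is generic. This proves the first assertion.

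The second follows by a standard argument. Let $P\subset G$ be the stabiliser of $\{0\}\times V'$, and let $U$ be the group of maps $(x_1,x')\mapsto(x_1+Tx',x')$ with $T\in\Hom_F(V',F)$. For $q\in P$, the elements $a_tqa_t^{-1}$ converge in $G$ as $t\to\infty$. Since $a_tq\Lambda=(a_tqa_t^{-1})a_t\Lambda$, the lattice $q\Lambda$ is generic if and only if $\Lambda$ is. Multiplication maps $P\times U$ diffeomorphically onto an open subset of $G$. By Fubini's theorem, $u\Lambda(0,\omega)$ is thus generic for almost all $u\in U$. Finally, $u\Lambda(0,\omega)=\Lambda(\bz,\omega)$ with $z_j=T\omega_j$.
\end{proof}

\section{Lattices attached to polynomials}\label{sec:poly}

Consider polynomials $f=c_0x^\nu+c_1x^{\nu-1}+\dots+c_\nu\in F[x]$. If $F=\R$, let $W$ be the space of all such polynomials. If $F=\C$, let $W$ be the space of binomials $c_0x^\nu+c_\nu$. Using real and imaginary parts of the coefficients, we identify $W$ with $\R^w$, where $w=n+1$ or $w=4$ respectively. Then $\Z^w$ corresponds to the polynomials with coefficients in $\fo$. The \emph{height} of $f$ is its largest coordinate in absolute value.

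Let $W^\circ$ be the open set of $f\in W$ with $c_0\disc f\ne0$ and $F[x]/(f)\cong V$ as $F$-algebras. For $f\in W^\circ$, fix such an isomorphism and let $\theta\in V$ be the image of $x$. Put
\[
\zeta_j=c_0\theta^j+c_1\theta^{j-1}+\dots+c_{j-1}\theta\qquad(1\le j\le\nu-1),
\]
and let $\cO_f$ be the $\fo$-lattice with basis $1,\zeta_1,\dots,\zeta_{\nu-1}$. Changing the isomorphism only permutes or conjugates coordinates, and so does not change $\mu(\cO_f)$. When $F=\R$ and $f\in\Z[x]$ is irreducible, $\cO_f$ is the usual order attached to $f$ in the field $\Q(\theta)$; see \cite{Nak}.

\begin{prop}\label{P:poly}
Let $\delta>0$. As $H\to\infty$, the number of $f\in W^\circ\cap\Z^w$ of height at most $H$ with $\mu(\cO_f)\ge\delta$ is $o(H^w)$.
\end{prop}

Call a closed box $B\subset W^\circ$ \emph{admissible} if $\theta$ can be chosen as a real-analytic function of $f$ on a connected open neighbourhood of $B$. Every point of $W^\circ$ is interior to such a box. For $g\in B$ write
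\[
\zeta_j(g)=(\phi_j(g),\kappa_j(g))\in F\times V',\qquad\phi=(\phi_1,\dots,\phi_{\nu-1}).
\]
The polynomials $g$ and $Hg$ have the same roots, so we may take $\zeta_j(Hg)=H\zeta_j(g)$.

\begin{lemma}\label{L:weyl}
Let $B$ be admissible. As $H\to\infty$, the points
\[
\bigl(f/H,\ H\phi(f/H)\bigr)\in B\times\mathbb T\qquad(f\in HB\cap\Z^w)
\]
become equidistributed for the product of Lebesgue measure and Haar measure.
\end{lemma}

\begin{proof}
Put $e(t)=\exp(2\pi it)$. Let $\mathbf h\in\fo^{\nu-1}$ be non-zero, let $\varphi=\re\sum_jh_j\phi_j$, and let $\psi$ be a smooth function on $W$. By Weyl's criterion it suffices to show that
\[
S(H)=H^{-w}\sum_{f\in HB\cap\Z^w}\psi(f/H)\,e\bigl(H\varphi(f/H)\bigr)
\]
tends to zero.

Let $\partial$ denote differentiation with respect to the real part of the constant term. For a fixed integer $l$ we have
\[
H\varphi\bigl((f+l)/H\bigr)=H\varphi(f/H)+l\,\partial\varphi(f/H)+O(1/H),
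\]
and replacing $f$ by $f+l$ in the summand changes $S(H)$ by $O(1/H)$. Averaging over $1\le l\le L$ gives
\[
\limsup_{H\to\infty}|S(H)|\le\max_B|\psi|\int_B\Bigl|\frac1L\sum_{l=1}^Le\bigl(l\,\partial\varphi(g)\bigr)\Bigr|\,dg.
\]
The right-hand side tends to zero as $L\to\infty$, provided that $\partial\varphi\notin\Z$ almost everywhere. As $\partial\varphi$ is real-analytic, it is enough to check that it is not constant.

Fix all the coefficients of an interior point $g$ of $B$ except $c_\nu$. We have $\varphi(g)=\re A(\theta_1)$, where
\[
A(x)=\sum_jh_j(c_0x^j+\dots+c_{j-1}x)
\]
has degree between $1$ and $\nu-1$. Neither $A$ nor the derivative $g'$ involves $c_\nu$, and differentiating the equation $g(\theta_1)=0$ gives
\[
\partial\varphi=-\re\frac{A'(\theta_1)}{g'(\theta_1)}.
\]
The rational function $A'/g'\in F(x)$ is non-zero and vanishes at infinity, so it is not constant. Its real part is therefore not constant on any non-empty open subset of $F$. As $c_\nu$ runs over an open subset of $F$, so does $\theta_1$, and the lemma follows.
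\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:poly}]
The set where $c_0\disc f=0$ is closed and has measure zero. The polynomials with $f/H$ in a sufficiently small neighbourhood of it form an arbitrarily small proportion of those of height at most $H$. For the remaining $f\in W^\circ$, the point $f/H$ lies in a fixed compact subset of $W^\circ$. It therefore suffices to count $f\in HB\cap\Z^w$ for one admissible box $B$.

Let $\mathbf 1=(1,\dots,1)\in V'$. For $g\in B$ put $\omega_j(g)=\kappa_j(g)-\phi_j(g)\mathbf 1$. These vectors form a basis $\omega(g)$ of $V'$, because $1,\zeta_1,\dots,\zeta_{\nu-1}$ is a basis of $V$. Define $b_t(x_1,x')=(x_1,x'+tx_1\mathbf 1)$, and set
\[
\Phi(t,g,\bz)=\mu\bigl(b_t\Lambda(\bz,\omega(g))\bigr),\qquad(t,g,\bz)\in[0,1]\times B\times\mathbb T.
\]
This function is upper semicontinuous by Lemma~\ref{L:usc}.

Let $f=Hg$, and multiply $\cO_f$ by $(1,H^{-1},\dots,H^{-1})\in V$. Its basis becomes
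\[
(1,H^{-1}\mathbf 1)=b_{1/H}(1,0),\qquad
\bigl(H\phi_j(g),\kappa_j(g)\bigr)=b_{1/H}\bigl(H\phi_j(g),\omega_j(g)\bigr).
\]
Hence
\[
\mu(\cO_f)=\Phi\bigl(1/H,\ f/H,\ H\phi(f/H)\bigr).
\]
By Lemma~\ref{L:weyl}, the uniform probability measures on the points at which $\Phi$ is evaluated here converge weakly to the normalised product measure on $\{0\}\times B\times\mathbb T$. The set $\{\Phi\ge\delta\}$ is closed, and it is null for the limit measure by Proposition~\ref{P:torus} and Fubini's theorem. The proportion of our points which lie in it therefore tends to zero.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:cubic}}\label{sec:proofs}

We begin with the signatures which have a real place.

\begin{theorem}\label{T:poly}
Suppose that $r\ge1$ and $r+s\ge3$, and let $\delta>0$. Let $\mathcal F(H)$ be the set of irreducible $f\in\Z[x]$ of degree $n=r+2s$ and height at most $H$, with exactly $r$ real roots, for which $\cO_f$ is the ring of integers of $K=\Q[x]/(f)$. Then $\#\mathcal F(H)\gg H^{n+1}$ for large $H$, and all but $o(H^{n+1})$ members of $\mathcal F(H)$ satisfy
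\[
M(K)<\delta\sqrt{|D_K|}.
\]
\end{theorem}

\begin{proof}
The second assertion follows from Proposition~\ref{P:poly} and \eqref{eq:transfer}.

For the first, recall that maximality of $\cO_f$ at a prime $p$ is a condition on $f$ modulo $p^2$; let $\beta(p)$ be its density. Bhargava, Shankar and Wang \cite{BSW} proved that, among all integer polynomials of degree $n$ ordered by height, those for which $\cO_f$ is maximal have density $\prod_p\beta(p)>0$. Consequently the polynomials which are maximal at all $p\le y$, but are not maximal, have a density which tends to zero as $y\to\infty$.

Now restrict to polynomials with exactly $r$ real roots, which occupy a positive proportion of the cube of side $2H$. Among them, the conditions at the primes $p\le y$ are congruences and so hold with relative density $\prod_{p\le y}\beta(p)$. Letting $y\to\infty$ shows that $\cO_f$ is maximal with relative density $\prod_p\beta(p)$. Reducible polynomials have density zero, and the result follows.
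\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $r+s=2$, the infimum is positive by Davenport's theorem. If $r+s=1$, we note that $M(\Q)=1/2$, and that $\xi=\sqrt{D_K}/4$ gives $M(K)\ge|D_K|/16$ for imaginary quadratic $K$. If $r+s\ge3$ and $r\ge1$, the infimum is zero by Theorem~\ref{T:poly}.

There remains the case $r=0$ and $\nu=s\ge3$. Let $\delta>0$, and consider $f=c_0x^s+c_s$ with $c_0,c_s\in\Z[i]$. By the usual squarefree sieve in $\Z[i]$, a positive proportion of these polynomials have $c_0c_s$ squarefree and $c_s$ not a unit. By Proposition~\ref{P:poly}, one of them satisfies $\mu(\cO_f)<\delta$.

Eisenstein's criterion, applied to $f$ and to its reciprocal polynomial, shows that $K=\Q(i)[x]/(f)$ is a field of signature $(0,s)$ in which every prime of $\Z[i]$ dividing $c_0c_s$ is totally ramified. The discriminant of $K$ over $\Q(i)$ is therefore divisible by $(c_0c_s)^{s-1}$. On the other hand, the elements $\zeta_j=c_0\theta^j$ are integral, and the basis $1,\zeta_1,\dots,\zeta_{s-1}$ has discriminant $\pm s^s(c_0c_s)^{s-1}$ over $\Z[i]$. Taking norms to $\Q$ gives $[\cO_K:\cO_f]\le s^s$. By \eqref{eq:transfer} we obtain $M(K)\le s^s\delta\sqrt{|D_K|}$, and $\delta$ was arbitrary.
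\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cubic}]
(i) The \emph{shape} of a totally real cubic field is the similarity class of the plane lattice obtained by projecting $\cO_K\subset\R^3$ orthogonally to $(1,1,1)$. When the fields are ordered by discriminant, their shapes are equidistributed for a probability measure on the space of shapes; this is a theorem of Terr, for which see \cite{BH}. Fix $\eta>0$. For large $X$, all but $\eta X$ of the fields with $D_K\le X$ then have shape in a compact set depending only on $\eta$.

For such a field, $\cO_K$ has a basis $1,\xi_1,\xi_2$ in which the projections of $\xi_1$ and $\xi_2$ have length $O_\eta(D_K^{1/4})$. The corresponding index form is
\[
\pm D_K^{-1/2}\prod_{1\le i<j\le3}\bigl(\xi^{(i)}-\xi^{(j)}\bigr),\qquad\xi=x\xi_1+y\xi_2,
\]
where the $\xi^{(i)}$ are the conjugates of $\xi$. Its coefficients are integers of size $O_\eta(X^{1/4})$. Setting $y=1$ gives a cubic polynomial $f$ with $\cO_f\cong\cO_K$, by the Delone--Faddeev correspondence, and $f$ determines $K$. Proposition~\ref{P:poly}, with $w=4$ and $H\asymp_\eta X^{1/4}$, shows that $\mu(\cO_K)\ge\delta$ for only $o(X)$ of these fields. Since $\eta$ was arbitrary, (i) follows from \eqref{eq:transfer}.

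(ii) Identify $\cX$ with the space of lattices in $\R^3$ up to scaling. Each ideal class of $K$ gives a compact orbit of the diagonal group in $\cX$. Let $\lambda_K$ be the average of the $h_K$ invariant probability measures on these orbits. The main theorem of \cite{ELMV} states that $\lambda_K$ converges weakly to the invariant probability measure on $\cX$ as $D_K\to\infty$. The set $\{\mu\ge\delta\}$ is closed and, by Proposition~\ref{P:torus}, null. Its $\lambda_K$-measure therefore tends to zero. But if $M(K)\ge\delta\sqrt{D_K}$, this set contains the orbit of $\cO_K$, and so has $\lambda_K$-measure at least $1/h_K$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section the signature is arbitrary. We write $D=|D_K|$, and implied constants may depend on $n$. For Theorem~\ref{T:lower}(i) we use a large modulus at which the units have a very small image. It is obtained by a pigeonhole argument going back to Prachar \cite{Pra}; compare \cite{APR}.

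\begin{lemma}\label{L:modulus}
Assume ERH, let $0<\eta<1$, and let $D$ be sufficiently large in terms of $n$ and $\eta$. There is an integer $b\ge2\sqrt D$ such that $(\cO_K/b\cO_K)^\times$ has order at least $b^n/2$ and exponent at most $D^{2\eta}$.
\end{lemma}

\begin{proof}
Put $Y=D^\eta$, $j=\lceil1/\eta\rceil$ and $L=\lfloor\log^2Y\rfloor$. For $1\le l\le L$, let $K_l$ be the field generated by the normal closure of $K$ and the $l$th roots of unity. Its degree is at most $n!\,l$ and its root discriminant is at most $lD$. By the Chebotarev theorem under ERH \cite[Th\'eor\`eme 4]{Ser}, the number of primes up to $x$ which split completely in $K_l$ is
\[
\frac{\operatorname{Li}(x)}{[K_l:\Q]}+O\bigl(\sqrt x\log(lDx)\bigr).
\]
Hence, for each $l$, there are at least $Y/(3\,n!\log Y)$ integers $k\in(Y/2,Y]$ for which $lk+1$ is a prime splitting completely in $K$. Since $L/(3\,n!\log Y)\ge j$, some $k$ occurs for $j$ distinct values $l_1,\dots,l_j$.

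Take $b=\prod_i(l_ik+1)$, so that $b\ge(Y/2)^j\ge2\sqrt D$. The group $(\cO_K/b\cO_K)^\times$ has order $\prod_i(l_ik)^n\ge b^n/2$. Its exponent divides $kl_1\cdots l_j$, which is at most $YL^j\le Y^2$.
\end{proof}

\begin{lemma}\label{L:count}
If $Z\ge D^{n/2}$, then $\cO_K$ has $O(R_KZ/\sqrt D)$ non-zero principal ideals of norm at most $Z$.
\end{lemma}

\begin{proof}
The logarithmic unit lattice has covolume $\asymp R_K$, and its non-zero vectors have length $\gg1$. Its quotient torus can thus be covered by $O(R_K)$ balls of bounded radius. So there are $O(R_K)$ elements $a\in V$ with $N(a)=1$ such that each ideal in question has a generator $\gamma$ with $|a\gamma|\ll Z^{1/n}$ for one of them.

The lattice $a\cO_K$ has covolume $\sqrt D$, and its non-zero vectors $v$ satisfy $|v|^n\ge N(v)\ge1$. By Minkowski's second theorem it has a fundamental domain of diameter $O(\sqrt D)$, which is $O(Z^{1/n})$. It therefore has $O(Z/\sqrt D)$ points in a ball of radius $O(Z^{1/n})$.
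\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
(i) We may assume that $D$ is large. Take $b$ from Lemma~\ref{L:modulus} with $\eta=\eps/(2n)$, supposing as we may that $\eps<1$. The unit group is generated by at most $n$ elements, so its image modulo $b$ has order at most $D^{2n\eta}=D^\eps$.

By the definition of $M(K)$, each invertible class modulo $b$ contains an element whose norm is at most $Z=2M(K)b^n$ in absolute value. If two such elements generate the same ideal, their classes differ by a unit. There are therefore at least $b^n/(2D^\eps)$ principal ideals of norm at most $Z$. The point $\xi=1/2$ shows that $M(K)\ge2^{-n}$, whence $Z\ge D^{n/2}$. Lemma~\ref{L:count} now gives
\[
\frac{b^n}{D^\eps}\ll\frac{R_KM(K)b^n}{\sqrt D},
\]
which is the first inequality. The second follows from Landau's bound $h_KR_K\ll\sqrt D(\log D)^{n-1}$.

(ii) We extend Heilbronn's argument \cite{Hei1,Hei2} from two inert primes to many. Let $\chi$ be a character of order $\ell$ modulo $p$, so that a prime $q\ne p$ is inert in $K$ exactly when $\chi(q)\ne1$. Put
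\[
y=(\log p)^5,\qquad J=\left\lfloor\frac{\log p}{60\log\log p}\right\rfloor.
\]
The Riemann Hypothesis for $L(s,\chi)$ gives
\[
\sum_{q\le y}\chi(q)\log q\ll\sqrt y\log^2(py)=o(y),
\]
so that $\sum_{q\le y}(1-\re\chi(q))\log q\sim y$. Hence there are at least $y/(3\log y)\ge2J$ inert primes up to $y$. Choose distinct ones $q_j$ for $-J\le j<J$.

The congruences
\[
a+jp\equiv q_j\pmod{q_j^2}\qquad(-J\le j<J)
\]
define one residue class for $a$, to a modulus which is at most $y^{4J}\le p^{1/3}$. This class has at least $p^{2/3}-1$ members in $(0,p)$. By the P\'olya--Vinogradov inequality, the sum of each non-principal power of $\chi$ over these members is $O(\sqrt p\log p)$. So one of them, say $a$, is congruent to $x^\ell$ modulo $p$ for some $x\in\Z$.

Let $\pi\in\cO_K$ be the norm of $1-\exp(2\pi i/p)$ from the $p$th cyclotomic field to $K$. It has norm $p$ and generates the totally ramified prime. For every $\gamma\in\cO_K$ it follows that
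\[
t=N_{K/\Q}(x-\pi\gamma)\equiv x^\ell\equiv a\pmod p.
\]
An inert prime cannot divide a norm exactly once, so $t\ne a+jp$ for $-J\le j<J$. Thus $|t|>Jp$, that is, $|N_{K/\Q}(x/\pi-\gamma)|>J$. This gives $M(K)\ge J$ and completes the proof.
\end{proof}

\end{document}
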